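\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathrm{E}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bb}{\bar\beta}

\begin{document}

\begin{center}
{\Large\bf STRONG ULTRAMETRICITY\\[2mm]
OF THE OVERLAP DISTRIBUTION\\[2mm]
IN THE SHERRINGTON--KIRKPATRICK MODEL}\\[5mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that in the Sherrington--Kirkpatrick model a violation of ultrametricity by any fixed amount has a probability which is exponentially small in the number of spins. This holds at every positive temperature and in every uniform external field, with no perturbation of the Hamiltonian. More precisely, every array of overlaps outside the support of the Parisi law has an extensive free energy cost. The same argument gives chaos in temperature and in field with exponential bounds.

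The Ghirlanda--Guerra identities are not used. One replica is coupled with a small exponent to the others, which are described by a branching diffusion. A fixed point argument selects the trial field in the resulting interpolation bound. The bound is then shown to be strict unless the additional replica follows a single line of descent of the diffusion.
\end{abstract}

\section{Introduction.}

In the Parisi solution of the Sherrington--Kirkpatrick (SK) model~\cite{SK,MPV}, the two smallest of the three overlaps among three replicas coincide. Baffioni and Rosati~\cite{BR} derived this ultrametric property from an {\it Ansatz} on the functional order parameter, and traced it to a branching diffusion. They also proved that, together with the Ghirlanda--Guerra identities~\cite{GG}, it fixes the law of all the overlaps.

No {\it Ansatz} is needed today. Panchenko~\cite{PanUM} showed that the identities imply ultrametricity, which settled the question for perturbed and generic models, and Jagannath~\cite{Jag} obtained approximate versions at finite volume. Aronow and Lopatto~\cite{AL} recently proved that the overlaps of the unperturbed model converge in law to the Parisi hierarchy. By these results the probability of a non-ultrametric triangle tends to zero as the number $N$ of spins grows.

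The replica method predicts more. Franz, Parisi and Virasoro~\cite{FPV} found that forcing three replicas into a non-ultrametric triangle costs a free energy of order $N$, so that such triangles should be exponentially rare. A proof along these lines was proposed by Talagrand, and the question appears as the problem of {\it strong ultrametricity} in~\cite{PanIntro}. It is not a consequence of ultrametricity in law. In the spherical 2-spin model, for instance, ultrametricity holds but is not always visible in the free energy~\cite{PT}.

Here we prove strong ultrametricity for the SK model at all temperatures and fields. Exponential bounds on a single overlap were known in several cases~\cite{TalBook,Chen17}; to our knowledge the result for triangles is new at every point of the spin glass phase. The proof also shows that two systems with different temperatures or fields pay an extensive cost for every value of their mutual overlap but one. For temperatures, this cost was predicted by Rizzo and Crisanti~\cite{RC}. Chaos in temperature itself has been proved for certain mixed models in~\cite{Chen14,PanChaos}, and for the SK model at zero field in~\cite{AL}.

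Besides the classical theory of the Parisi formula, we rely on two preprints of Lopatto on the Parisi measure~\cite{L1,L2}. They enter only through Theorem~\ref{th:supp} and Lemma~\ref{le:gamma}.

The argument runs as follows. We recall the order parameter and its diffusion (sect.~\ref{s:model}), then state the result and reduce it to a free energy estimate (sect.~\ref{s:main}). We bound the constrained free energy by a Guerra--Talagrand interpolation~\cite{Gue,Tal06}, in which one replica carries a small exponent, as in the Franz--Parisi potential~\cite{FP} (sect.~\ref{s:bound}). We then choose the trial field self-consistently, and the gain over the unconstrained system becomes a sum of nonnegative terms (sect.~\ref{s:fix}). Finally we find all the cases in which this sum vanishes (sect.~\ref{s:rigid}).

\section{Overlaps and the order parameter.}
\label{s:model}

Let $J_{ij}$ be independent standard Gaussian variables. For $\sigma,\tau\in\{-1,1\}^N$ put
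\[
H_N(\sigma)=\frac1{\sqrt{2N}}\sum_{i,j=1}^NJ_{ij}\sigma_i\sigma_j,\qquad
Q(\sigma,\tau)=\frac1N\sum_i\sigma_i\tau_i ,
\]
so that $\E H_N(\sigma)H_N(\tau)=NQ(\sigma,\tau)^2/2$. For $\theta=(\beta,h)$ with $\beta>0$ and $h\ge0$, the Boltzmann weight is $\exp H^\theta(\sigma)$, where $H^\theta(\sigma)=\beta H_N(\sigma)+h\sum_i\sigma_i$. The partition function is $Z_N(\theta)$. Replicas $\sigma^1,\sigma^2,\ldots$ are sampled independently with the same $J$, and $Q_{ab}=Q(\sigma^a,\sigma^b)$. We write $\PP_N$ for their law averaged over $J$.

Let $\cX$ be the set of distribution functions of probability measures on $[0,1]$. It is convex and compact in $L^1$. For $\zeta\in\cX$ let $f_\zeta(t,y)$ solve
\begin{equation}
\partial_tf+\frac{\beta^2}2\left(f''+\zeta(t)f'^2\right)=0,\qquad f(1,y)=\log2\cosh y,
\label{pde}
\end{equation}
where primes on $f$ denote derivatives in $y$. We use the following standard facts~\cite{AC1,AC2,JT}. The function $f_\zeta$ is even in $y$, with $|f_\zeta'|<1$ and $0<f_\zeta''\le1$. Its $y$-derivatives are bounded and continuous. Both $f_\zeta$ and these derivatives depend continuously on $\zeta$ in the uniform norm, and It\^o's formula applies to them. In particular, along a solution of
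\begin{equation}
dY_t=\beta^2\zeta(t)f_\zeta'(t,Y_t)\,dt+\beta\,dW_t
\label{sde}
\end{equation}
the process $f'_\zeta(t,Y_t)$ is a martingale with differential $\beta f_\zeta''(t,Y_t)dW_t$. The process $f''_\zeta(t,Y_t)$ is a martingale on any interval where $\zeta=0$.

The Parisi formula~\cite{Gue,Tal06} states that
\begin{equation}
p:=\lim_{N\to\infty}\frac1N\E\log Z_N(\theta)
=\min_{\zeta\in\cX}\Big\{f_\zeta(0,h)-\frac{\beta^2}2\int_0^1t\,\zeta(t)\,dt\Big\}.
\label{parisi}
\end{equation}
The minimizer is unique~\cite{AC2}. It is the functional order parameter $x(t)=\mu([0,t])$, and $\mu$ is the Parisi measure.

\begin{theorem}[Lopatto~\cite{L1,L2}]
\label{th:supp}
The support of $\mu$ is an interval $[q_-,q_+]\subset[0,1)$, possibly reduced to a point. Moreover $q_-=0$ if and only if $h=0$.
\end{theorem}

Write $f=f_x$. For $t\ge q_+$ we have $x(t)=1$ and $f(t,y)=\log2\cosh y+\beta^2(1-t)/2$. We use these formulas to extend $x$ and $f$ to $t>1$. Let $X$ solve (\ref{sde}) on $[0,\infty)$ with $\zeta=x$ and $X_0=h$, and set
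\[
m_t=f'(t,X_t),\qquad \chi_t=\beta f''(t,X_t),\qquad \Gamma(t)=\E m_t^2 .
\]
Then $dm_t=\chi_tdW_t$ and $\Gamma'(t)=\E\chi_t^2$. The minimality of $x$ gives \cite[Proposition~1]{Chen17}
\begin{equation}
\Gamma(t)=t,\qquad\Gamma'(t)\le1\qquad(q_-\le t\le q_+).
\label{opt}
\end{equation}
We need the second condition at all times. The following lemma is proved in the Appendix.

\begin{lemma}
\label{le:gamma}
We have $\Gamma'(t)\le1$ for all $t\ge0$, with strict inequality outside $[q_-,q_+]$.
\end{lemma}

Two elementary facts will also be used. First, after time $1$ the drift of $X$ is $\beta^2\tanh X$. Such a diffusion is a mixture of two Brownian motions with drifts $\pm\beta^2$, with weights $(1\pm\tanh X_1)/2$. The sign of the drift is $m_\infty=\lim m_t$. Second, for $t\le1$ there is a constant $C$ such that
\begin{equation}
C^{-1}e^{-2y}\le1-f'(t,y)\le Ce^{-2y}\qquad(y\ge0).
\label{tail}
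\end{equation}
Indeed $1-f'(t,y)=\E[2/(1+e^{2X_1})\mid X_t=y]$, and $X_1-y$ is the sum of a Gaussian and a bounded variable.

\section{The cost of an overlap constraint.}
\label{s:main}

For $k\ge2$ consider the arrays $(q_{ab})_{a\ne b\le k}$, symmetric in $a,b$, such that
\[
q_-\le q_{ab}\le q_+,\qquad q_{ab}\ge\min(q_{ac},q_{bc})\quad\hbox{for distinct }a,b,c.
\]
If $h>0$, let $\cU_k$ be the set of these arrays. If $h=0$, let $\cU_k$ be the set of their gauge transforms $(\eta_aq_{ab}\eta_b)$, with $\eta_a=\pm1$.

We shall also consider a second pair of parameters $\bar\theta=(\bb,\bar h)$, with $\bb>0$ and $\bar h\ge0$, possibly equal to $\theta$. The objects attached to it carry a bar. For $c^2\le q_-\bar q_-$ let $(z,\bar z)$ be a centered Gaussian pair with variances $q_-,\bar q_-$ and covariance $c$. Following Chen~\cite{Chen14}, put
\[
\psi(c)=\E\,f'(q_-,h+\beta z)\,\bar f'(\bar q_-,\bar h+\bb\bar z).
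\]
By (\ref{opt}), $\psi$ maps its domain into itself. In the interior of the domain, $\psi'(c)$ is the mean of the product of $\beta f''$ and $\bb\bar f''$. These are two different random variables with second moments at most one, so $\psi'(c)<1$. Hence $\psi$ has a unique fixed point $c_*$. We have $c_*=0$ if $h\bar h=0$, and $c_*=q_-$ if $\bar\theta=\theta$.

\begin{theorem}
\label{th:main}
Let $\beta>0$, $h\ge0$ and $\delta>0$.
\begin{enumerate}
\item[a)] For every $k\ge2$ there is $c>0$ such that, for all large $N$,
\[
\PP_N\Big(\mathrm{dist}\big((Q_{ab})_{a\ne b\le k},\,\cU_k\big)\ge\delta\Big)\le e^{-cN}.
\]
In particular, the event $|Q_{12}|\le\min(|Q_{13}|,|Q_{23}|)-\delta$ has exponentially small probability.
\item[b)] Let $\bar\theta\ne\theta$, and sample $\sigma$ at $\theta$ and $\tau$ at $\bar\theta$, with the same $J$. There is $c>0$ such that, for all large $N$,
\[
\PP_N\big(|Q(\sigma,\tau)-c_*|\ge\delta\big)\le e^{-cN}.
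\]
\end{enumerate}
\end{theorem}

The set $\cU_k$ cannot be replaced by a smaller closed set. By \cite[Theorem~1.2]{AL} the overlaps converge to those of the Ruelle cascade of $\mu$, with independent signs when $h=0$. This law charges every binary genealogy~\cite{BS,BR}, so its support is all of $\cU_k$. Note also that the theorem remains true if the Boltzmann weights are multiplied by arbitrary factors $e^{o(N)}$, with a uniform $o(N)$, even when these factors depend on $J$. Such a change can destroy the Ghirlanda--Guerra identities.

To prove the theorem we take $n=1$ or $n=2$ {\it reference} replicas $\sigma^a$ at $\theta$, and one {\it probe} replica $\tau$ at $\bar\theta$. For $r\in[-1,1]^n$ define
\begin{equation}
Z_N(q,r)=\sum_{Q(\sigma^1,\sigma^2)=q,\ Q(\sigma^a,\tau)=r_a}
\exp\Big(\sum_{a\le n}H^\theta(\sigma^a)+H^{\bar\theta}(\tau)\Big).
\label{constr}
\end{equation}
When $n=1$, the variable $q$ and its constraint are omitted. We call $(q,r)$ {\it costly} if there is $\delta>0$ such that
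\[
\frac1N\E\log Z_N(q',r')\le np+\bar p-\delta
\]
for all large $N$ and all attainable $(q',r')$ within distance $\delta$ of $(q,r)$.

The reference replicas define a tree $T$. For $n=1$ it is the half-line $T_1=[0,\infty)$. For $n=2$ and $q\in[q_-,q_+]$ it consists of two half-lines $T_1,T_2$ glued along $[0,q]$. For $t\in T$ we write $|t|$ for the height of $t$, and $[0,t]$ for the path from the root to $t$.

\begin{proposition}
\label{pr:key}
Let $n=1$, or let $n=2$ and $q\in[q_-,q_+]$. If $(q,r)$ is not costly, then one of the following holds.
\begin{enumerate}
\item[i)] $r_a=c_*$ for all $a\le n$.
\item[ii)] $\bar\theta=\theta$, and $r_a=\eta\cdot\mathrm{length}([0,t]\cap T_a)$ for all $a\le n$, for some $t\in T$ with $q_-<|t|\le q_+$ and some sign $\eta$. If $h>0$, then $\eta=1$.
\end{enumerate}
\end{proposition}

The proposition is proved in the next three sections.

\begin{proof}[Proof of Theorem~\ref{th:main}]
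The logarithms of all our partition functions are Lipschitz in $J$ with constant $O(\sqrt N)$, and each overlap takes $N+1$ values. By Gaussian concentration and (\ref{parisi}), every costly point therefore has a neighbourhood of exponentially small $\PP_N$-probability. Part b) follows from the case $n=1$ and compactness.

Now let $\bar\theta=\theta$, so that $c_*=q_-$. The case $n=1$ shows that every point outside $\cU_2$ is costly. Take a triangle outside $\cU_3$. If $q_{12}\notin\cU_2$, the case $n=1$ applies to it. Otherwise we may assume $q=q_{12}\in[q_-,q_+]$, after a gauge transformation if $h=0$. Up to the sign $\eta$, the exceptional values of $r$ are $(t,t)$ with $q_-\le t\le q$, and $(t,q)$ or $(q,t)$ with $q\le t\le q_+$. All of them give triangles in $\cU_3$, so our triangle is costly.

Finally, an array whose triangles all lie in $\cU_3$ belongs to $\cU_k$. This is the definition if $h>0$. If $h=0$, the absolute values are ultrametric, so the relation ``$a=b$ or $q_{ab}\ne0$'' is an equivalence. Inside a class all the products $q_{ab}q_{bc}q_{ac}$ are positive, so the signs have the form $\eta_a\eta_b$. Thus every point outside $\cU_k$ has a neighbourhood of exponentially small probability, and compactness gives~a).
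\end{proof}

\section{A bound along the branching diffusion.}
\label{s:bound}

Let $W^a$, $a\le n$, be Brownian motions which coincide up to time $q$ and have independent increments afterwards. Let $(\cF_t)_{t\ge0}$ be their filtration, and let $X^a,m^a,\chi^a$ be the processes of sect.~\ref{s:model} driven by $W^a$. We regard $W,X,m,\chi$ as processes indexed by $T$, and put $x(t)=x(|t|)$. Integrals over $T$ are taken with respect to length, so the trunk is counted once. The norm of $L^2(T)$ is $\|\cdot\|$.

A {\it trial} is a triple $(\kappa,\rho,\zeta)$ with $\kappa\in L^1(T)\cap L^2(T)$, $\|\kappa\|^2\le\rho\le1$ and $\zeta\in\cX$. Given a trial, put
\begin{equation}
K(t)=\int_{[0,t]}\kappa,\qquad K_a=\int_{T_a}\kappa,\qquad e_a=r_a-K_a,\qquad
L=\int_Tx\kappa\,m\,dt+\sum_ae_am^a_\infty .
\label{KL}
\end{equation}
With an independent standard Gaussian variable $g$, define the trial field
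\begin{equation}
Y_\rho=\bar h+\bb\Big(\int_T\kappa\,dW+\sqrt{\rho-\|\kappa\|^2}\,g\Big)+\beta\bb L
\label{field}
\end{equation}
and the value
\begin{equation}
V=\E\bar f_\zeta(\rho,Y_\rho)
-\beta\bb\Big(\int_Tx\kappa K\,dt+\sum_ae_aK_a+\frac12\sum_ae_a^2\Big)
-\frac{\bb^2}2\int_\rho^1s\,\zeta(s)\,ds .
\label{V}
\end{equation}

\begin{proposition}
\label{pr:bound}
If $V<\bar p$ for some trial with $\rho<1$, then $(q,r)$ is costly.
\end{proposition}

\begin{proof}
Let $(q',r')$ be attainable and within distance $\delta\le1$ of $(q,r)$. For $\sigma=(\sigma^a)_{a\le n}$, let $\cS(\sigma)$ be the set of $\tau$ such that $(\sigma,\tau)$ satisfies the constraints $(q',r')$. Let $\cS$ be the set of $\sigma$ for which $\cS(\sigma)$ is not empty. For $0<\varepsilon<1$ put
\[
\bar Z(\sigma)=\sum_{\tau\in\cS(\sigma)}\exp H^{\bar\theta}(\tau),\qquad
\Phi_N=\frac1N\E\log\sum_{\sigma\in\cS}\bar Z(\sigma)^\varepsilon\exp\sum_aH^\theta(\sigma^a).
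\]
We shall prove that
\begin{equation}
\Phi_N\le np+\varepsilon V+C(\varepsilon^2+\delta),
\label{goal}
\end{equation}
with $C$ independent of $N,\varepsilon,\delta$. Since $\bar Z(\sigma)\le\bar Z(\sigma)^\varepsilon Z_N(\bar\theta)^{1-\varepsilon}$, this gives
\[
\frac1N\E\log Z_N(q',r')\le np+\bar p-\varepsilon(\bar p-V)+C(\varepsilon^2+\delta)+o(1).
\]
The proposition follows by choosing first $\varepsilon$ and then $\delta$ small.

\medskip\noindent{\it Cascades.}
Let $K^a(t)$ be the value of $K$ at height $t$ on $T_a$, and put
\[
\rho_1=\int_{|t|\le1}\kappa^2,\qquad\lambda_a=\beta\bb\,(r_a-K^a(1)).
\]
We may take $\zeta=0$ on $[0,\rho)$, since this does not change $V$. For the moment, replace $x$ on $[0,1]$ and $\zeta$ on $[\rho_1,1]$ by step functions with strictly increasing values in $(0,1)$. We include $q$ among the break points $0=s_0<\dots<s_l=1$ of $x$. All the constants below are uniform in these approximations. Put $\hat x=x$ if $n=1$. If $n=2$, put $\hat x=x/2$ on $[0,q)$ and $\hat x=x$ on $[q,1]$.

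Let $v_\alpha$ be the weights of a Ruelle cascade with parameters $\hat x_j=\hat x(s_j)$, $j<l$, whose edges carry independent marks. We recall two properties \cite[Ch.~2]{PanBook}, \cite[Ch.~14]{TalBook}. Let $G_l$ be a function of the marks on the path to a leaf, and define $G_j=\hat x_j^{-1}\log\E_j\exp(\hat x_jG_{j+1})$, where $\E_j$ averages the mark at depth $j+1$. Then $\E\log\sum_\alpha v_\alpha\exp G_l(\alpha)=G_0$. Moreover, the marks of a leaf sampled with weights proportional to $v_\alpha\exp G_l(\alpha)$ have density
\begin{equation}
\prod_{j<l}\exp\big(\hat x_j(G_{j+1}-G_j)\big)
\label{tilt}
\end{equation}
with respect to their original law.

As marks at depth $j+1$ we take copies of the increments of $(W^a)_{a\le n}$ on $[s_j,s_{j+1}]$. Each leaf then carries a copy $W_\alpha$ of $W$ up to height $1$. Put $z^a(\alpha)=W^a_\alpha(1)$ for $1\le a\le n$, and $z^0(\alpha)=\int_{|t|\le1}\kappa\,dW_\alpha$. For two leaves which separate at height $t$, these fields have covariances
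\[
C^{aa}(t)=t,\qquad C^{12}(t)=\min(t,q),\qquad C^{a0}(t)=K^a(t),\qquad C^{00}(t)=\int_{|s|\le t}\kappa^2 .
\]
Let $(y^a(\alpha))_{0\le a\le n}$ be a centered Gaussian family with covariances $C^{ab}(t)^2/2$. By the Schur product theorem it exists and is again a sum of independent contributions of the edges.

Take also a second cascade $\tilde v_{\tilde\alpha}$, associated with $\zeta$ on $[\rho_1,1]$. On it take Gaussian fields $\tilde z,\tilde y$, with covariances $s-\rho_1$ and $(s^2-\rho_1^2)/2$ for leaves which separate at level $s$. Let $z_i,\tilde z_i$, $i\le N$, be copies of $z,\tilde z$. All these families are independent. We write $\tilde\E$ for the average over the variables with a tilde.

\medskip\noindent{\it Interpolation.}
For $0\le u\le1$ define
\begin{align*}
A_u(\sigma,\alpha)&=\sum_{a=1}^n\Big\{\beta\sqrt u\,\big[H_N(\sigma^a)+\sqrt Ny^a(\alpha)\big]
+\sum_i\big[h+\beta\sqrt{1-u}\,z_i^a(\alpha)\big]\sigma_i^a\Big\},\\
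\bar A_u(\tau,\alpha,\tilde\alpha)&=\bb\sqrt u\,\big[H_N(\tau)+\sqrt N(y^0(\alpha)+\tilde y(\tilde\alpha))\big]
+\sum_i\big[\bar h+\bb\sqrt{1-u}\,(z_i^0(\alpha)+\tilde z_i(\tilde\alpha))\big]\tau_i,\\
F_u(\sigma,\alpha)&=\tilde\E\log\sum_{\tilde\alpha}\tilde v_{\tilde\alpha}\sum_{\tau\in\cS(\sigma)}\exp\bar A_u,\qquad
\varphi(u)=\frac1N\E\log\sum_\alpha v_\alpha\sum_{\sigma\in\cS}\exp(A_u+\varepsilon F_u).
\end{align*}
Take any two of the $n+1$ single-replica Hamiltonians appearing here. The $u$-derivative of their covariance is $N(Q-C)^2/2$ times the product of their inverse temperatures, where $Q$ is the overlap of the two configurations and $C$ is the covariance of their cavity fields. It is always nonnegative.

The Hessian of $\log\sum v_\alpha\exp(A_u+\varepsilon F_u)$ in the Gaussian variables without a tilde has two parts. The first is $\varepsilon$ times the Gibbs average of the Hessian of $F_u$. In the Gaussian interpolation formula this part combines with the $u$-derivative through the variables with a tilde. Since $Q=C=1$ on the diagonal, their joint contribution to $\varphi'$ is $-\varepsilon\bb^2/4$ times an average of $(Q(\tau,\tau')-s)^2$, and is nonpositive.

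The second part is the Gibbs covariance of the gradient of $A_u+\varepsilon F_u$. As a function of the values of the Hamiltonians, $A_u+\varepsilon F_u$ has nonnegative partial derivatives. The term with two independent samples of $(\sigma,\alpha)$ is therefore nonpositive. The term with a single sample contributes at most
\[
\frac{\beta^2}2(q'-q)^2+\frac{\varepsilon\beta\bb}2\sum_a(r_a'-K^a(1))^2+\varepsilon^2\bb^2 ,
\]
where we used $(Q(\tau,\tau')-\rho_1)^2\le4$ in the last summand. Hence
\begin{equation}
\varphi(1)\le\varphi(0)+\frac{\varepsilon\beta\bb}2\sum_a(r_a-K^a(1))^2+C(\varepsilon^2+\delta).
\label{deriv}
\end{equation}

\medskip\noindent{\it The end points.}
At $u=1$ the spins and the cascades decouple. With $\beta_0=\varepsilon\bb$ and $\beta_a=\beta$ for $a\ge1$, the first cascade contributes $\frac14\int_0^1\hat x\,d\big[\sum_{a,b=0}^n\beta_a\beta_b(C^{ab})^2\big]$. Dropping the nonnegative term $a=b=0$, we get
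\begin{equation}
\varphi(1)\ge\Phi_N+\frac{n\beta^2}2\int_0^1t\,x\,dt+\varepsilon\beta\bb\int_{|t|\le1}x\kappa K\,dt
+\frac{\varepsilon\bb^2}2\int_{\rho_1}^1s\,\zeta\,ds .
\label{one}
\end{equation}

At $u=0$ we add to $\bar A_0$ the vanishing term $N\sum_a\lambda_a(Q(\sigma^a,\tau)-r'_a)$, and then drop all the constraints. The sites decouple, and
\[
\varphi(0)\le\E\log\sum_\alpha v_\alpha\sum_{\sigma\in\{\pm1\}^n}
\exp\Big(\sum_a\sigma^a(h+\beta z^a(\alpha))+\varepsilon\Xi\Big)-\varepsilon\lambda\cdot r',
\]
where $\Xi=\bar f_\zeta(\rho_1,\bar h+\bb z^0(\alpha)+\lambda\cdot\sigma)$. For $\varepsilon=0$ the recursion gives $G_j=\sum_af_x(s_j,h+\beta W^a(s_j))$. By Jensen's inequality,
\[
\varphi(0)\le nf_x(0,h)+\log\E_*\exp(\varepsilon\Xi)-\varepsilon\lambda\cdot r' ,
\]
where $\E_*$ is the averaged Gibbs expectation at $\varepsilon=0$.

By (\ref{pde}) and It\^o's formula, (\ref{tilt}) is the Girsanov density of (\ref{sde}) on $T$. So under $\E_*$ the process $h+\beta W_\alpha$ has the law of $X$ up to height $1$. Given this process, the $\sigma^a$ are independent with means $\tanh X_1^a$, like the $m^a_\infty$. In particular $z^0$ has the law of a Gaussian plus a bounded variable, and $\log\E_*\exp(\varepsilon\Xi)\le\varepsilon\E_*\Xi+C\varepsilon^2$. Thus
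\begin{equation}
\varphi(0)\le nf_x(0,h)
+\varepsilon\,\E\bar f_\zeta\Big(\rho_1,\bar h+\frac{\bb}\beta\int_{|t|\le1}\kappa\,dX+\lambda\cdot m_\infty\Big)
-\varepsilon\lambda\cdot r+C(\varepsilon^2+\delta).
\label{zero}
\end{equation}

We combine (\ref{deriv})--(\ref{zero}) and let the step functions tend to $x$ and $\zeta$ in $L^1$. The diffusions converge by Gronwall's lemma. It remains to recognize $V$. Given $\cF_1$ and $m_\infty$, the variable $\beta^{-1}\int_{|t|>1}\kappa\,dX$ is Gaussian, with mean $\beta\sum_a(K_a-K^a(1))m^a_\infty$ and variance $\|\kappa\|^2-\rho_1$. On $[\rho_1,\rho]$ the equation for $\bar f_\zeta$ is the backward heat equation. Therefore the expectation in (\ref{zero}) equals $\E\bar f_\zeta(\rho,Y_\rho)$. Finally,
\[
\lambda\cdot r-\frac{\beta\bb}2\sum_a(r_a-K^a(1))^2=\frac{\beta\bb}2\sum_a\big(r_a^2-K^a(1)^2\big)
=\beta\bb\Big(\int_{|t|>1}\kappa K\,dt+\sum_ae_aK_a+\frac12\sum_ae_a^2\Big).
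\]
As $x=1$ above height $1$, this proves (\ref{goal}).
\end{proof}

\section{A self-consistent trial field.}
\label{s:fix}

We look for a trial in which the covariance $K(t)$ of the cavity fields equals the correlation of the probe magnetization with $m_t$. This is expressed by an operator $U$ which maps fields to magnetizations. It is modelled on the state evolution of message passing algorithms~\cite{Bol,Mon,Sel}, although no result on those algorithms is needed.

If $h>0$, put $t_0=0$ and $t_{j+1}=\Gamma(t_j)$. By Lemma~\ref{le:gamma} and (\ref{opt}) we have $t<\Gamma(t)<q_-$ on $[0,q_-)$, so $t_j$ increases to $q_-$. Let $\cH\subset L^2(T)$ be the closed subspace of functions which are constant on each interval $(t_j,t_{j+1}]$. If $h=0$ there are no such intervals, and $\cH=L^2(T)$. Define $U:\cH\to L^2(\cF_\infty)$ by
\[
U1_{(t_j,t_{j+1}]}=m_{t_j}-m_{t_{j-1}},\qquad
U\phi=\int_T\phi\,\chi\,dW\quad\hbox{if $\phi=0$ on $[0,q_-]$},
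\]
with $m_{t_{-1}}=0$. These pieces are orthogonal, and $\E(m_{t_j}-m_{t_{j-1}})^2=t_{j+1}-t_j$. By Lemma~\ref{le:gamma}, $U$ is a contraction. Also $U1_{[0,t]}=m_t$ for $|t|\ge q_-$.

Let $\xi\in L^2(\cF_\infty)$ with $\E\xi^2\le1$, and put $\kappa=U^*\xi$. Then $\|\kappa\|^2\le\E\xi^2$. Testing against the sign of $\kappa$ gives
\begin{equation}
\int_{|t|>R}|\kappa|\le\sqrt{n(1-\Gamma(R))}\qquad(R\ge q_-),
\label{tight}
\end{equation}
and the right side tends to $0$ as $R\to\infty$. So $\kappa\in L^1(T)$, and
\begin{equation}
K(t)=\E\,\xi m_t\quad(|t|\ge q_-),\qquad K_a=\E\,\xi m^a_\infty .
\label{cons}
\end{equation}
Introduce the clock $\ell(t)=\int_{|s|\le t}\kappa^2$. Put $t^+=t_{j+1}$ if $t_j\le t<t_{j+1}$, and $t^+=t$ if $t\ge q_-$. The variable $U(\kappa1_{\{|s|\le t^+\}})$ is $\cF_t$-measurable. Its second moment is at most $\ell(t^+)$, and its scalar product with $\xi$ equals $\ell(t^+)$. The Cauchy--Schwarz inequality gives
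\begin{equation}
\E\big(\E[\xi\mid\cF_t]\big)^2\ge\ell(t^+)\ge\ell(t).
\label{bessel}
\end{equation}

Given a trial, we continue the field $Y_\rho$ up to time $1$ by the equation (\ref{sde}) for $(\bb,\zeta)$, with independent noise. For $\rho\le s\le1$ put $M_s=\bar f'_\zeta(s,Y_s)$ and $\gamma(s)=\E M_s^2$.

\begin{lemma}
\label{le:fix}
There are $\xi$ and a trial with $\kappa=U^*\xi$ such that
\[
\xi=\E[M_1\mid\cF_\infty],\qquad\gamma(\rho)=\rho<1,
\]
and such that $\zeta$ minimizes $\tilde\zeta\mapsto\int_\rho^1\tilde\zeta(s)(\gamma(s)-s)\,ds$ over $\cX$. For this trial, $\bb^2\E\bar f_\zeta''(\rho,Y_\rho)^2\le1$.
\end{lemma}

\begin{proof}
Consider the triples $(\xi,\rho,\zeta)$ with $\E\xi^2\le\rho\le1$ and $\zeta\in\cX$, with the weak topology for $\xi$. They form a compact, convex, metrizable set. To such a triple we associate the trial $(U^*\xi,\rho,\zeta)$, and then the set of all triples
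\[
\big(\E[M_\rho\mid\cF_\infty],\ \E M_\rho^2,\ \tilde\zeta\big)
\]
in which $\tilde\zeta$ minimizes the linear functional in the statement. This is a nonempty convex subset of the same set.

We check that the graph of this correspondence is closed. Along a convergent sequence of triples, $\kappa$ converges weakly. By (\ref{tight}), $L$ converges almost surely. The Gaussian term of (\ref{field}) has variance $\bb^2\rho$, and its covariances with $W$ converge. It therefore converges in law jointly with $W$, and hence jointly with any fixed $\cF_\infty$-measurable variables. The same is then true of $Y_\rho$. By the continuity properties of $\bar f_\zeta$, the first two components of the image converge. The function $\E[M_s^2\mid Y_\rho=y]$ is bounded and, by Gronwall's lemma, continuous in $(\zeta,\rho,s,y)$. So $1_{[\rho,1]}(s)(\gamma(s)-s)$ converges in $L^1$, and limits of minimizers are minimizers.

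The Kakutani--Fan--Glicksberg theorem~\cite{Gli} now gives a fixed point. At this point $\xi=\E[M_\rho\mid\cF_\infty]=\E[M_1\mid\cF_\infty]$, and $\rho<1$ because $|M_\rho|<1$.

For the last assertion let $\nu$ be the probability measure on $[\rho,1]$ with distribution function $\zeta$, and let $G(s)=\int_s^1(\gamma(w)-w)\,dw$. The linear functional equals $\int G\,d\nu$ at $\zeta$, so $s_*=\min\mathrm{supp}\,\nu$ minimizes $G$ on $[\rho,1]$. Since $G'(1)=1-\gamma(1)>0$, we have $s_*<1$. Also $G'(s_*)=0$, because either $s_*$ is an interior point or $s_*=\rho=\gamma(\rho)$. Hence $G''(s_*)\ge0$, that is, $\bb^2\E\bar f_\zeta''(s_*,Y_{s_*})^2\le1$. On $[\rho,s_*)$ we have $\zeta=0$, so $\bar f_\zeta''(s,Y_s)$ is a martingale there and the same bound holds at $\rho$.
\end{proof}

To compare the value of this trial with $\bar p$ we use the control representation of Auffinger and Chen~\cite{AC2}, in the martingale form due to Mourrat~\cite{Mou}. We include the short proof, since we need a general filtration and the case of equality. Let $S(a)=\inf_y(\log2\cosh y-ay)$ for $|a|\le1$.

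\begin{lemma}
\label{le:var}
Let $B$ be a Brownian motion and $M$ a martingale with $|M|\le1$, in the same filtration $(\cG_s)$. Let $0\le s_0<1$, let $y\in L^2(\cG_{s_0})$, and let $\zeta\in\cX$. Then
\[
\E\bar f_\zeta(s_0,y)\ge\E\big[M_1\big(y+\bb(B_1-B_{s_0})\big)+S(M_1)\big]
+\frac{\bb^2}2\int_{s_0}^1\zeta(s)\,\E M_s^2\,ds .
\]
Equality holds if and only if $M_1=\tanh Y_1$, where $Y$ is the solution of (\ref{sde}) for $(\bb,\zeta)$ driven by $B$, with $Y_{s_0}=y$.
\end{lemma}

\begin{proof}
Put $\hat Y_s=y+\bb(B_s-B_{s_0})+\bb^2\int_{s_0}^s\zeta M\,dw$. By It\^o's formula,
\[
\E\log2\cosh\hat Y_1=\E\bar f_\zeta(s_0,y)
+\frac{\bb^2}2\int_{s_0}^1\zeta\,\E\big[M_s^2-(M_s-\bar f'_\zeta(s,\hat Y_s))^2\big]ds .
\]
The left side is at least $\E[M_1\hat Y_1+S(M_1)]$, and $\E M_1M_s=\E M_s^2$. This gives the inequality. Equality means that $M_1=\tanh\hat Y_1$ and that $\zeta M_s=\zeta\bar f'_\zeta(s,\hat Y_s)$ almost everywhere, and the latter says that $\hat Y=Y$. Conversely, if $M_1=\tanh Y_1$ then $M_s=\bar f'_\zeta(s,Y_s)$, and both conditions hold.
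\end{proof}

From now on the trial is that of Lemma~\ref{le:fix}. We arrange its Gaussian inputs into a single Brownian motion $B$ on $[0,1]$. For $s<\|\kappa\|^2$ let $t(s)=\inf\{t:\ell(t)>s\}$, and put
\[
\cG_s=\cF_{t(s)},\qquad B_s=\int_{|t|\le t(s)}\kappa\,dW .
\]
At $s=\|\kappa\|^2$ put $\cG_s=\cF_\infty$ and $B_s=\int_T\kappa\,dW$. After this time we continue $B$ with independent increments, and add them to the filtration. The time change is deterministic, so $B$ is a $(\cG_s)$-Brownian motion. We realize $g$ and the noise after time $\rho$ through $B$, so that $Y_\rho=\bar h+\bb B_\rho+\beta\bb L$. We extend $M_s=\E[M_1\mid\cG_s]$ and $\gamma(s)=\E M_s^2$ to all $s\in[0,1]$. Finally, let $\bar X,\bar m,\bar\chi$ be the processes of sect.~\ref{s:model} for $\bar\theta$, driven by this $B$.

\begin{proposition}
\label{pr:gap}
We have $V\le\bar p$. If $V=\bar p$, then $r_a=K_a$ for all $a$, and $M_1=\bar m_1$.
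\end{proposition}

\begin{proof}
We first show that
\begin{equation}
\gamma(s)\ge s\qquad(0\le s\le\rho).
\label{above}
\end{equation}
For $s<\|\kappa\|^2$ this is (\ref{bessel}) at $t=t(s)$. For $\|\kappa\|^2\le s\le\rho$, the Gaussian Poincar\'e inequality in the variable $B_\rho-B_s$ and Lemma~\ref{le:fix} give
\[
\rho-\gamma(s)=\E\,\mathrm{Var}(M_\rho\mid\cG_s)\le(\rho-s)\,\bb^2\E\bar f''_\zeta(\rho,Y_\rho)^2\le\rho-s .
\]

Next, $x$ vanishes below $q_-$, so (\ref{cons}) gives
\[
\E M_1L=\E\,\xi L=\int_Tx\kappa K\,dt+\sum_ae_aK_a .
\]
We insert in (\ref{V}) the case of equality of Lemma~\ref{le:var}, with $s_0=\rho$ and $y=Y_\rho$. The terms coming from $L$ cancel. With $I=\E[M_1(\bar h+\bb B_1)+S(M_1)]$ we obtain
\[
V=I+\frac{\bb^2}2\int_\rho^1\zeta\,(\gamma(s)-s)\,ds-\frac{\beta\bb}2\sum_ae_a^2 .
\]
Now apply Lemma~\ref{le:var} to the same martingale, with $s_0=0$, $y=\bar h$ and the order parameter $\bar x$. If $D\ge0$ is the difference between its two sides, then (\ref{parisi}) reads
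\[
\bar p=D+I+\frac{\bb^2}2\int_0^1\bar x\,(\gamma(s)-s)\,ds .
\]
Subtracting,
\begin{equation}
\bar p-V=D+\frac{\bb^2}2\int_0^\rho\bar x\,(\gamma(s)-s)\,ds
+\frac{\bb^2}2\int_\rho^1(\bar x-\zeta)(\gamma(s)-s)\,ds+\frac{\beta\bb}2\sum_ae_a^2 .
\label{sumrule}
\end{equation}
The second term is nonnegative by (\ref{above}), and the third by the minimality of $\zeta$. So $V\le\bar p$. If $V=\bar p$, then all the $e_a$ vanish and $D=0$, which means that $M_1=\tanh\bar X_1$.
\end{proof}

\section{Constraints of zero cost.}
\label{s:rigid}

We now prove Proposition~\ref{pr:key}. Suppose that $(q,r)$ is not costly. By Propositions~\ref{pr:bound} and~\ref{pr:gap}, $r_a=K_a$ and $M=\bar m$. It remains to determine $\kappa$. Undoing the time change,
\[
\E[\xi\mid\cF_t]=\bar m_{\ell(t)},\qquad
\xi=\bar m_0+\int_T\bar\chi_{\ell(|t|)}\,\kappa(t)\,dW_t .
\]
Above height $q_-$, the equation $\kappa=U^*\xi$ therefore reads $\kappa(t)=\kappa(t)\,\E[\chi_t\bar\chi_{\ell(|t|)}]$ almost everywhere. By Lemma~\ref{le:gamma}, both factors in the expectation have second moment at most one. Consequently
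\begin{equation}
\chi_t=\bar\chi_{\ell(|t|)}\ \hbox{ a.s.},\qquad|t|\le q_+,
\label{lock}
\end{equation}
for almost every $t\in T$ such that $|t|>q_-$ and $\kappa(t)\ne0$.

\medskip\noindent{\it First case: $\kappa=0$ almost everywhere above height $q_-$.}
All the $r_a$ then equal $c=K(q_-)$. If $h=0$, then $c=0=c_*$. If $h>0$, then (\ref{bessel}) gives $\ell(t_{j+1})\le\bar\Gamma(\ell(t_j))$. Since $\bar\Gamma$ is increasing and fixes $\bar q_-$, induction gives $\ell(t_j)\le\bar q_-$ for all $j$. Thus $\|\kappa\|^2\le\bar q_-$, and $(W_{q_-},B_{\bar q_-})$ is a Gaussian pair with covariance $c$. The diffusions $X$ and $\bar X$ have no drift before $q_-$ and $\bar q_-$ respectively. By (\ref{cons}),
\[
c=\E\,m_{q_-}\bar m_{\bar q_-}=\psi(c).
\]
Hence $c=c_*$, which is alternative i).

\medskip\noindent{\it Second case: $\kappa\ne0$ on a set of positive length above height $q_-$.}
Fix a point $t$ of this set at which (\ref{lock}) holds. We identify the path $[0,t]$ with a real interval.

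The equations for $X$ and $\bar X$ have additive noise and drifts which are smooth in space. Their Malliavin derivatives with respect to $W$, at a point $s\in T$ with $|s|<t$, are
\[
\nabla_sX_t=\beta\,1_{[0,t]}(s)\exp\Big(\beta\int_{|s|}^tx\chi\Big),\qquad
\nabla_s\bar X_{\ell(t)}=\bb\,\kappa(s)\exp\Big(\bb\int_{\ell(|s|)}^{\ell(t)}\bar x\bar\chi\Big).
\]
Differentiating (\ref{lock}) we get, almost surely and for almost every such $s$,
\[
\beta f'''(t,X_t)\,\nabla_sX_t=\bb\bar f'''(\ell(t),\bar X_{\ell(t)})\,\nabla_s\bar X_{\ell(t)} .
\]
For every $s$ the function $f''(s,\cdot)$ is positive and integrable, so it is not constant. By Girsanov's theorem, for $0<s<t$ the law of $(X_s,X_t)$ is equivalent to Lebesgue measure on the plane. In particular the event $\mathcal A=\{f'''(t,X_t)\ne0\}$ has positive probability. On $\mathcal A$ the left side is nonzero exactly when $s\in[0,t]$. It follows that
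\begin{equation}
\kappa=0\quad\hbox{a.e. on }\{s\in T:|s|<t\}\setminus[0,t].
\label{off}
\end{equation}
On $[0,t]$, the function $\kappa$ is a nonzero multiple of the ratio of the two exponentials. So it has a Lipschitz version without zeros, and for almost every $s\in[0,t]$
\begin{equation}
\frac{\kappa'(s)}{\kappa(s)}=\bb\,\kappa(s)^2\,\bar x(\ell(s))\,\bar\chi_{\ell(s)}-\beta\,x(s)\,\chi_s
\qquad\hbox{a.s. on }\mathcal A .
\label{ode}
\end{equation}

On $[0,q_-]$ the function $\kappa$ is continuous and constant on each $(t_j,t_{j+1}]$, so it is constant. For almost every $s\in(q_-,t)$, (\ref{lock}) makes the right side of (\ref{ode}) a deterministic multiple of $\chi_s$. The left side is deterministic, whereas $\chi_s$ is not almost surely constant on $\mathcal A$. So both sides vanish, and $\kappa$ equals a constant $\eta\ne0$ on $[0,t]$.

Using (\ref{lock}) again, we find
\[
\bar m_{\ell(t)}=\eta\,m_t+\big(\bar m_{\ell(q_-)}-\eta\,m_{q_-}\big).
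\]
Given $\cF_{q_-}$, both $m_t$ and $\bar m_{\ell(t)}$ have laws with support $[-1,1]$. The only affine maps of this interval onto itself are $y\mapsto\pm y$. Hence $\eta=\pm1$, $\ell(s)=s$ for $s\le t$, and $\bar m_t=\eta m_t$. Taking conditional expectations gives $\bar m_s=\eta m_s$, and then $\bar\chi_s=\chi_s$, for all $s\le t$.

Now (\ref{ode}) gives $\bb\bar x=\beta x$ almost everywhere on $[0,t]$. Comparing the two diffusion equations, we get $\bar X_t-\bar h=\eta(\bb/\beta)(X_t-h)$. Since $X_t$ has full support and $\bar f'$ is odd, the identity $\bar m_t=\eta m_t$ becomes
\[
\bar f'\Big(t,\ \eta\bar h+\frac{\bb}\beta(y-h)\Big)=f'(t,y)\qquad\hbox{for all real }y .
\]
Letting $y\to\infty$ and using (\ref{tail}), we obtain $\bb=\beta$. Setting $y=0$ then gives $\eta\bar h=h$. Thus $\bar\theta=\theta$, and $\eta=1$ if $h>0$.

These conclusions hold for almost every $t$ above height $q_-$ at which $\kappa(t)\ne0$. By (\ref{off}), the corresponding paths $[0,t]$ are nested. Therefore $\kappa=\eta1_{[0,t_*]}$ for some $t_*\in T$ with $q_-<|t_*|\le q_+$. Since $r_a=K_a$, this is alternative ii). The proof of Proposition~\ref{pr:key}, and with it that of Theorem~\ref{th:main}, is complete.\qed

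\section{Conclusions}

In the SK model the arrays of overlaps with no extensive cost are exactly those allowed by the Parisi hierarchy, at every temperature and field. The branching diffusion which produces ultrametricity in~\cite{BR} thus also governs the exponential scale. By the identity (\ref{sumrule}), an additional replica avoids a cost only if its local susceptibility agrees with that of the diffusion wherever the two are correlated above $q_-$. This forces it to follow one branch of the tree. The last step uses the dependence of the Ising susceptibility on the local field, a dependence which is absent in the spherical model of~\cite{PT}.

The proof does not give an explicit value for the constant in Theorem~\ref{th:main}. Obtaining the power laws predicted in~\cite{FPV,RC} would require a quantitative version of sect.~\ref{s:rigid}. Mixed models whose Parisi measure has gaps are not covered, since Lemma~\ref{le:gamma} is not available for them.

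\section{Appendix}

We prove Lemma~\ref{le:gamma}. On $[q_-,q_+]$ the assertion is (\ref{opt}). On $[0,q_-]$ the process $\chi$ is a martingale, and $\chi_{q_-}$ is a nonconstant continuous function of $W_{q_-}$. Hence $\Gamma'(t)<\Gamma'(q_-)\le1$ for $t<q_-$. It remains to consider $t>q_+$, where $\Gamma'(t)=\beta^2\E\cosh^{-4}X_t$ is smooth.

\medskip\noindent{\it Zero field.}
By (\ref{pde}), the Girsanov density of $X$ with respect to $\beta W$ on $[0,t]$ is
\[
\exp\int_0^tx(s)\,d\big[f(s,\beta W_s)\big]=\exp\Big(f(t,\beta W_t)-\int f(s,\beta W_s)\,\mu(ds)\Big).
\]
Therefore, with $g$ a standard Gaussian variable,
\begin{gather*}
\Gamma'(t)=2\beta^2e^{\beta^2(1-t)/2}\,\E\,\phi\big(\beta\sqrt{t-q_+}\,g\big),\\
\phi(y)=\E\Big[\cosh^{-3}(y+\beta W_{q_+})\exp\Big(-\int f(s,\beta W_s)\,\mu(ds)\Big)\Big].
\end{gather*}
The last integrand is even and log-concave as a function of the pair $(y,W)$. Approximating the integral in $\mu$ by finite sums and applying Pr\'ekopa's theorem, we see that $\phi$ is even and log-concave. It is then nonincreasing in $|y|$. So $\Gamma'$ is strictly decreasing on $[q_+,\infty)$, and (\ref{opt}) gives the result.

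\medskip\noindent{\it Positive field.}
We use the following case of \cite[Theorem~2.3]{L2}, written in our units. Let $h>0$, and consider (\ref{pde}) and (\ref{sde}) on a time interval of any finite length, with a nondecreasing coefficient taking values in $[0,1]$. If the coefficient is constant near an interior time $t$, then
\begin{equation}
\Gamma(t)\le t\,\Gamma'(t)\ \hbox{ and }\ \Gamma''(t)=0\quad\Longrightarrow\quad\Gamma'''(t)>0 .
\label{lop}
\end{equation}
Since $x=1$ above $q_+$, moving the terminal time beyond $1$ changes $f$ only by a constant. So (\ref{lop}) holds at every $t>q_+$.

We now repeat on $[q_+,\infty)$ the argument used in~\cite{L2} to exclude gaps. Put $\Delta(t)=\Gamma(t)-t\Gamma'(t)$. By (\ref{opt}), $\Delta(q_+)\ge0$. Since $\Gamma\to1$ and $\Gamma'$ is integrable, $\Delta$ is positive at arbitrarily large times. If $\Delta\le0$ somewhere in $(q_+,\infty)$, then $\Delta$ has a nonpositive local minimum at some $t>q_+$. At that point $\Delta'=-t\Gamma''=0$ and $\Delta''=-t\Gamma'''\ge0$, which contradicts (\ref{lop}). Hence $\Delta>0$ on $(q_+,\infty)$. The ratio $\Gamma(t)/t$ is then decreasing, and
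\[
\Gamma'(t)<\frac{\Gamma(t)}t<\frac{\Gamma(q_+)}{q_+}=1\qquad(t>q_+).
\]
This completes the proof.\qed

\end{document}
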